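\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Real}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\jl}{\langle\ell\rangle}
\newcommand{\bW}{\mathbf W}
\newcommand{\bR}{\mathbf R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\numberwithin{equation}{section}

\begin{document}
\title[Normal coordinates at infinity]{Normal coordinates at infinity and the classification of Ricci-flat ALE ends}
\author{Claude}
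\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $m\geq4$ we construct normal coordinates at the infinity of an $m$-dimensional Ricci-flat ALE end. If the end is not flat, they can be centered, and are then unique up to an orthogonal transformation. In these coordinates the metric is a convergent power series in $1/\abs x$. The Weyl tensor at infinity of Wang and Yin is the first of a sequence of moments, which determine the metric and can be prescribed freely subject to an exponential bound. This classifies the ends by the solutions of a linear equation. We also show that in dimension four a logarithmic term is in general unavoidable in Bianchi and harmonic coordinates.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be an end of a Riemannian manifold $(M,g)$ of dimension $m\geq4$. We call $\Omega$ a \emph{Ricci-flat ALE end} if
\begin{enumerate}
\item $\Ric(g)=0$ on $\Omega$;
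\item $\operatorname{Vol}(B(o,r)\cap\Omega)\geq cr^m$ for some $o\in M$, some $c>0$ and all large $r$;
\item $\abs{Rm}\in L^{m/2}(\Omega)$.
\end{enumerate}
By Bando, Kasue and Nakajima \cite[Theorem 1.5, Remarks 1.8]{BKN}, after a compact set is removed, $\Omega$ has a finite fundamental group $G$, and its universal cover carries harmonic coordinates $y$, with values in the exterior of a ball of $\Real^m$, such that
\begin{equation}\label{eqn:bkn}
\partial^{\alpha}(g_{ij}-\delta_{ij})=O(\abs y^{1-m-\abs\alpha})\qquad\text{for all }\alpha.
\end{equation}
Below, coordinates always live on this cover, and objects that agree near infinity are identified.

For nontrivial $G$, the order of decay was raised to $m$ by Cheeger and Tian \cite{CT} and by Kr\"oncke and Szab\'o \cite{KS}. Biquard and Hein \cite{BH} identified the term of order $m$ when $m=4$. For all $m$ and $G$, Wang and Yin \cite{WY} found Bianchi coordinates, that is, coordinates with $\partial_ig_{ij}=\frac12\partial_jg_{ii}$, in which
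\begin{equation}\label{eqn:wy}
g_{ij}=\delta_{ij}+W_{iabj}\frac{x_ax_b}{\abs x^{m+2}}+O(\abs x^{-m-1}).
\end{equation}
They proved that the Weyl tensor $W$ is an invariant of the end. They also asked for coordinates that are unique up to rotation and whose expansion carries more of the geometry. The tensor $W$ has since been used in the desingularization of Einstein orbifolds \cite{Yao}, and extended to scalar-flat four-manifolds \cite{You}.

Higher order terms have been studied in harmonic coordinates. Chen \cite{Chen} obtained an asymptotic expansion to all orders. It has no logarithms if $m\geq5$, while for $m=4$ logarithms are allowed but not shown to occur. For even $m\geq6$, analyticity at infinity is contained in the work of Beig and Chru\'sciel \cite{BC} on static spacetimes. These results do not say which coefficients are invariants, or which values they can take.

\subsection{The main results}

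We write $f=O(\abs x^{-\tau})$ only if also $\partial^\alpha f=O(\abs x^{-\tau-\abs\alpha})$ for all $\alpha$. Let $S\subset\Real^m$ be the unit sphere and $\norm{\cdot}$ the norm of $L^2(S)$. A function is \emph{analytic at infinity} if it is a real analytic function of $(1/\abs x,x/\abs x)$ near $\{0\}\times S$.

\begin{defn}
Coordinates $x$ are \emph{normal} if $g_{ij}x_j=x_i$ and $g_{ij}-\delta_{ij}=O(\abs x^{-\tau})$ for some $\tau>1$.
\end{defn}

For $\ell\geq2$, let $\cW_\ell$ be the space of symmetric matrices $P=(P_{ij})$ of homogeneous polynomials of degree $\ell$ such that
\[
P_{ij}x_j=0,\qquad P_{ii}=0,\qquad\partial_jP_{ij}=0,\qquad\triangle P_{ij}=0.
\]
For $P\in\cW_\ell$ put $\widehat P=P/\abs x^{2\ell+m-2}$, which satisfies the same four equations. The elements of $\cW_2$ are the matrices $W_{iabj}x_ax_b$ with $W$ a Weyl tensor.

\begin{thm}\label{thm:main1}
Let $\Omega$ be a Ricci-flat ALE end of dimension $m\geq4$.

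(I) Normal coordinates $x$ exist. For each Euclidean motion $\iota$ there is exactly one normal coordinate system $x'$ with $x'=\iota(x)+o(1)$, and there are no others.

(II) In normal coordinates $g_{ij}$ is analytic at infinity, and it is the sum of a convergent series
\begin{equation}\label{eqn:series}
g=\delta+\sum_{k\geq m}h_k,\qquad h_k=\widehat W_{k-m+2}+q_k(W_2,\dots,W_{k-2m+2}).
\end{equation}
Here $h_k$ is homogeneous of degree $-k$, $W_\ell\in\cW_\ell$, and
\begin{equation}\label{eqn:growth}
\limsup_{\ell\to\infty}\norm{W_\ell}^{1/\ell}<\infty.
\end{equation}
The polynomial maps $q_k$ depend only on $m$ and $k$. They vanish for $k<2m$, and their values are orthogonal to $\cW_{k-m+2}$ in $L^2(S)$.

(III) Conversely, for every sequence $W_\ell\in\cW_\ell$ satisfying \eqref{eqn:growth}, the series \eqref{eqn:series} converges near infinity to a Ricci-flat metric for which $x$ is normal.
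\end{thm}

We call the $W_\ell$ the \emph{moments} of the end. The first one is the tensor in \eqref{eqn:wy}. By (III), every Weyl tensor occurs there.

The moments depend on $\iota$, and this dependence turns out to be linear. Let
\[
\bR(h)_{ijkl}=\tfrac12(\partial_j\partial_kh_{il}+\partial_i\partial_lh_{jk}-\partial_i\partial_kh_{jl}-\partial_j\partial_lh_{ik})
\]
be the linearized curvature. A \emph{Weyl field} is a map $\bW=O(\abs x^{-m-2})$ from a neighborhood of infinity in $\Real^m$ to the space of Weyl tensors that satisfies the Euclidean second Bianchi identity. To an end with normal coordinates we attach the Weyl field
\[
\bW=\sum_{\ell\geq2}\bR(\widehat W_\ell).
\]

\begin{thm}\label{thm:main2}
(a) The map $g\mapsto\bW$ is a bijection from Ricci-flat ALE metrics in normal coordinates onto Weyl fields.

(b) If $x'=\iota(x)+o(1)$ are two normal coordinate systems, then $\bW=\iota^*\bW'$.

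(c) Ricci-flat ALE ends, up to isometry near infinity, correspond bijectively to pairs $(G,\bW)$, up to Euclidean motions. Here $\bW$ is a Weyl field, and $G$ is a finite group of Euclidean motions that preserves $\bW$ and acts freely near infinity.
\end{thm}

If $\Omega$ is not flat, let $\bW^{(0)}$ be the first nonzero homogeneous term of $\bW$, and let $\bW^{(1)}$ be the term whose degree is one lower. We call $x$ \emph{centered} if $\int_S\langle\bW^{(1)},\partial_i\bW^{(0)}\rangle=0$ for all $i$. The next statement answers the question of Wang and Yin.

\begin{cor}\label{cor:center}
A nonflat Ricci-flat ALE end has centered normal coordinates, and they are unique up to $O(m)$.
\end{cor}

We then return to the gauges of \cite{BKN,WY}. The following theorem extends \eqref{eqn:wy} by $m-1$ further explicit terms. It also shows that Theorem \ref{thm:main1}(II) fails in these gauges in dimension four.

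\begin{thm}\label{thm:gauge}
Let $\Omega$ be a Ricci-flat ALE end with moments $W_\ell$, and let $\varepsilon>0$.

(a) There are Bianchi coordinates, and also harmonic coordinates, in which
\[
g=\delta+\sum_{\ell=2}^{m+1}\widehat W_\ell+O(\abs x^{-2m+\varepsilon}).
\]
If $m\geq5$, one can take $\varepsilon=0$ and $g_{ij}$ analytic at infinity.

(b) Let $m=4$. In any Bianchi or harmonic coordinates satisfying \eqref{eqn:wy}, the projection of $g_{ij}(r\theta)$ to the spherical harmonics of degree six is
\[
r^{-8}\log r\;Y_{ij}(\theta)+O(r^{-8}).
\]
Moreover, $Y\neq0$ if and only if both $W^+$ and $W^-$ are nonzero.
\end{thm}

Finally, we give two applications.

\begin{thm}\label{thm:app}
Let $x$ be normal coordinates on a Ricci-flat ALE end.

(a) The holonomy algebra of the end is the Lie subalgebra of $\mathfrak{so}(m)$ generated by the images of the maps $\bW(x):\Lambda^2\to\Lambda^2$.

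(b) If $m$ is even, then $\abs x^{-4}g$ extends real analytically to $z=0$ in the coordinates $z=x/\abs x^2$. If $m$ is odd, it extends smoothly in these coordinates only when $g$ is flat.
\end{thm}

For earlier analytic compactifications, see \cite{Kro} in the hyperk\"ahler four-dimensional case and \cite{BC} for even $m\geq6$.

\begin{rem}
Theorem \ref{thm:main1} is a Riemannian counterpart of Geroch's multipole conjectures for static spacetimes of dimension $3+1$. There the moments determine the metric by Beig and Simon \cite{BS}, and existence results are due to Friedrich \cite{Fri} and Herberthson \cite{Her}. Our results concern ends only. We do not decide which ends can be filled in by a complete Ricci-flat manifold.
\end{rem}

\subsection{Idea of the proofs}

In normal coordinates the metric is a curve of metrics on $S$, parametrized by $t=\log\abs x$. The decaying solutions of the linearized equation are the $\widehat P$, which decay like $e^{-(\ell+m-2)t}$. A logarithm would appear if a nonlinear term with this decay had a component in $\cW_\ell$.

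Chen \cite{Chen} rules out such resonances for $m\geq5$ by counting the degrees of spherical harmonics in Cartesian components. We count instead the first entry of the highest weight under $SO(m)$, which we call the level. The level is subadditive under products and is not changed by differentiation. A term of level $\ell$ that is at least quadratic in the moments therefore decays at least like $e^{-(\ell+2(m-2))t}$, and there is no resonance in any dimension.

For convergence we weight level $\ell$ by $e^{\ell\sigma(t)}$. A small variation of $\sigma$ compensates for the loss of derivatives, as in the abstract Cauchy--Kovalevskaya theorem \cite{Nis} and in the Gevrey estimates of Foias and Temam \cite{FT}. A given end is first estimated with a bounded $\sigma$. Solving a Dirichlet problem upgrades this to $\sigma(t)=t+O(1)$. With such a weight the equation can be integrated from $t=\infty$, with the moments as data. The solution is then holomorphic and $2\pi i$-periodic in $t$, which means that it is a power series in $1/\abs x$.

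Section \ref{sec:alg} contains the algebra, and Section \ref{sec:normal} constructs the coordinates. Section \ref{sec:einstein} turns the Einstein equation into integral equations. Theorems \ref{thm:main1} and \ref{thm:main2} are proved in Section \ref{sec:infinity}, Theorem \ref{thm:gauge} in Section \ref{sec:gauge}, and Theorem \ref{thm:app} in Section \ref{sec:app}.

\section{Algebraic preliminaries}\label{sec:alg}

\subsection{Notations}

We set
\[
n=m-1,\qquad\mu=m-2,\qquad\jl=1+\ell,\qquad r=\abs x=e^t,\qquad\theta=x/r.
\]
The Euler field is $E=x_i\partial_i$, and the Bianchi operator is $B(h)_j=\partial_ih_{ij}-\frac12\partial_jh_{ii}$. Without a subscript, $\nabla$, $\tr$ and $\dv$ refer to the round metric $g_S$. A tensor field of rank $p$ along $S$ is regarded as a map $S\to(\mathbb C^m)^{\otimes p}$, and tensor fields on $S$ are the tangential ones. The group $O(m)$ acts on these fields in the natural way.

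\subsection{The level of a tensor field}

The \emph{level} of an irreducible representation of $SO(m)$ is the first entry of its highest weight. Equivalently, it is the largest $\abs j$ such that the rotation by $\phi$ in a fixed plane has a weight $e^{ij\phi}$. Spherical harmonics of degree $j$ have level $j$. The representations $\mathbb C^m$ and $\Lambda^2\mathbb C^m$ have level $1$.

Let $\Pi_\ell$ be the orthogonal projection of tensor fields onto the sum of the irreducible subrepresentations of level $\ell$. We say that $f$ has level $\ell$ if $\Pi_\ell f=f$. Equivariant linear operators, such as contractions and $\nabla$, commute with $\Pi_\ell$.

\begin{lem}\label{lem:level}
Let $f$ and $f'$ have levels $\ell$ and $\ell'$, and let $f$ have rank $p$.
\begin{enumerate}[(a)]
\item $\Pi_j(f\otimes f')=0$ unless $\abs{\ell-\ell'}\leq j\leq\ell+\ell'$.
\item The components of $f$ are sums of spherical harmonics of degrees $j$ with $\abs{j-\ell}\leq p$. If $f$ is a $2$-form, then $\abs{j-\ell}\leq1$.
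\item $\sup\abs f\leq C\jl^{\mu/2}\norm f$ and $C^{-1}\jl\norm f\leq\norm f_{H^1}\leq C\jl\norm f$, where $C=C(m,p)$.
\end{enumerate}
\end{lem}

\begin{proof}
Weights add in a tensor product. So $V''\subset V\otimes V'$ implies that the level of $V''$ is at most the sum of the other two. It also implies $V\subset V''\otimes V'^*$ and $V'\subset V''\otimes V^*$, and dual representations have equal levels. This gives (a). Part (b) is the same inequality for the tensor product of the spherical harmonics of degree $j$ with $(\mathbb C^m)^{\otimes p}$ or $\Lambda^2\mathbb C^m$. Part (c) follows from (b), since these harmonics have eigenvalue $j(j+\mu)$ and form a space of dimension at most $C\langle j\rangle^\mu$.
\end{proof}

\subsection{Decomposition of symmetric tensors}

A symmetric $2$-tensor on $S$ is \emph{TT} if its trace and divergence vanish. The next lemma is well known; see \cite{RO}.

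\begin{lem}\label{lem:TT}
The space of TT tensors is the orthogonal sum of the $\cW_\ell$, $\ell\geq2$. Each $P\in\cW_\ell$ has level $\ell$ and satisfies $(\nabla^*\nabla+2)P=\ell(\ell+\mu)P$.
\end{lem}

\begin{proof}
Extend a tangential trace-free tensor $v$ homogeneously to $\Real^m\setminus\{0\}$. It is TT if and only if $\partial_jv_{ij}=0$. Since $x_j\triangle v_{ij}=\triangle(x_jv_{ij})-2\partial_jv_{ij}$, the componentwise Laplacian of $S$ preserves TT tensors. It acts on them as $-(\nabla^*\nabla+2)$. Diagonalizing it on each level gives the decomposition and the eigenvalues.

The coefficients of $P$ form a traceless tensor in the kernel of the symmetrization $S^2\otimes S^\ell\to S^1\otimes S^{\ell+1}$. This kernel is zero for $\ell<2$ and has Young diagram $(\ell,2)$ for $\ell\geq2$. Its traceless part has highest weight $(\ell,2,0,\dots,0)$, or $(\ell,\pm2)$ if $m=4$ \cite[\S19.5]{FH}.
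\end{proof}

Let $\pi_\ell$ be the orthogonal projection onto $\cW_\ell$. By Lemma \ref{lem:TT}, $\pi_\ell=\pi_\ell\Pi_\ell$. Every symmetric tensor on $S$ decomposes as
\[
u=\tfrac1n(\tr u)g_S+u^\perp+\sum_\ell\pi_\ell u,
\]
where $u^\perp$ is trace-free and orthogonal to all TT tensors. The conformal Killing operator has injective symbol. Hence $\dv$ maps the space of such tensors $u^\perp$ isomorphically onto the orthogonal complement of the conformal Killing $1$-forms \cite{York}. Let $K$ be the inverse, extended by zero on the conformal Killing forms. It is equivariant and bounded from $L^2$ to $H^1$, so
\begin{equation}\label{eqn:K}
\norm{K\beta}\leq C\jl^{-1}\norm\beta\qquad\text{if $\beta$ has level $\ell$.}
\end{equation}

The following lemma will recover the components of the Einstein equation that we do not solve directly.

\begin{lem}\label{lem:bianchi}
Let $k\geq m$, and let
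\[
U=r^{-k-2}\big(r(dr\otimes\beta+\beta\otimes dr)+r^2\kappa\big),
\]
where $\beta$ is a conformal Killing form on $S$ and $\kappa$ is a symmetric tensor on $S$ orthogonal to all TT tensors. If $B(U)=0$, then $U=0$.
\end{lem}

\begin{proof}
The radial and tangential parts of $B(U)=0$ are
\[
\dv\beta+\tfrac k2\tr\kappa=0,\qquad(\mu-k)\beta+\dv\kappa-\tfrac12d\tr\kappa=0.
\]
Pair the second equation with $\beta$ and integrate by parts. The symmetric part of $\nabla\beta$ is $\frac1n(\dv\beta)g_S$, so the first equation gives
\[
(k-\mu)\norm\beta^2+\frac{n-2}{nk}\norm{\dv\beta}^2=0.
\]
Thus $\beta=0$. The two equations now say that $\kappa$ is TT, so $\kappa=0$.
\end{proof}

\subsection{Weyl fields}

\begin{lem}\label{lem:weyl}
The map $(W_\ell)\mapsto\sum\bR(\widehat W_\ell)$ is a bijection from the sequences satisfying \eqref{eqn:growth} onto the Weyl fields. The term $\bR(\widehat W_\ell)$ is homogeneous of degree $-\ell-m$ and has level $\ell$.
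\end{lem}

\begin{proof}
Let $P\in\cW_\ell$ and $k=\ell+\mu$. The tensor $\widehat P$ is harmonic, trace-free and divergence-free. So it solves the linearized Einstein equation, and $\bR(\widehat P)$ is a Weyl field. It has level $\ell$ by equivariance. Differentiating $\widehat P_{ij}x_j=0$ and using Euler's relation, we get
\begin{equation}\label{eqn:radial}
\bR(\widehat P)_{iajb}x_ax_b=-\tfrac12k(k-1)\widehat P_{ij}.
\end{equation}

Conversely, a Weyl field is closed and coclosed in each pair of indices, hence harmonic. It is therefore a sum of homogeneous Weyl fields whose norms grow at most exponentially. Let $\bW$ be one of them, of degree $-k-2$ with $k\geq m$. Then $v_{ij}=\bW_{iajb}x_ax_b$ is tangential, trace-free, divergence-free and harmonic. So $v=\widehat P$ for some $P\in\cW_{k-\mu}$.

In view of \eqref{eqn:radial}, it remains to see that $v=0$ implies $\bW=0$. The $2$-forms $\omega_a=\bW_{ijab}x_b\,dx_i\wedge dx_j$ are closed by the two Bianchi identities. If $v=0$, then $E\lrcorner\,\omega_a=0$, and Cartan's formula gives $(1-k)\omega_a=0$. So the closed forms $\bW_{ijab}\,dx_a\wedge dx_b$ are also annihilated by $E$, and Cartan's formula gives $k\bW=0$.
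\end{proof}

\section{Normal coordinates at infinity}\label{sec:normal}

In this section we prove Theorem \ref{thm:main1}(I), together with a first estimate of the metric. Set
\[
\mathcal U(\eta,R)=\{z\in\mathbb C^m:\abs{\operatorname{Re}z}>R,\ \abs{\operatorname{Im}z}<\eta\abs{\operatorname{Re}z}\}.
\]
We call a coordinate system \emph{good} if $g_{ij}-\delta_{ij}$ extends holomorphically to some $\mathcal U(\eta,R)$ and is bounded there by $C\abs z^{-\mu}$. Euclidean motions preserve this property.

\begin{lem}\label{lem:good}
The harmonic coordinates $y$ of \eqref{eqn:bkn} are good.
\end{lem}

\begin{proof}
We use the parameter trick of Angenent \cite{Ang}. For $\abs{y_0}$ large, put $v(y)=g(y_0+\abs{y_0}y/2)-\delta$ on the unit ball $D$. Then $\norm v_{C^3}\leq C\abs{y_0}^{-\mu}$. Moreover, $v$ solves a fixed system $\triangle v=Q(v,\partial v,\partial^2v)$, where $Q$ is analytic and vanishes to second order at $0$.

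Fix $\chi\in C_c^\infty(D)$ with $\chi(0)=1$. For small $b\in\Real^m$, the function $v_b(y)=v(y+\chi(y)b)$ has the same boundary values as $v$. It solves a transformed system $\mathcal P(b,v_b)=0$. The map $\mathcal P:\mathbb C^m\times C^{2,\alpha}\to C^\alpha$ is holomorphic near $(0,0)$, satisfies $\mathcal P(b,0)=0$, and its derivative in the second variable at $(0,0)$ is $\triangle$.

By the implicit function theorem, for small $(b,\varphi)$ there is a unique small solution $w(b,\varphi)$ with boundary values $\varphi$. It is holomorphic in $(b,\varphi)$, and $\norm{w(b,\varphi)}_{C^{2,\alpha}}\leq C\norm\varphi_{C^{2,\alpha}}$. For real $b$ we have $v(b)=v_b(0)=w(b,v|_{\partial D})(0)$. The right-hand side is the required extension, on a complex ball independent of $y_0$.
\end{proof}

\begin{prop}\label{prop:normal}
Let $y$ be good coordinates. There is exactly one normal coordinate system $x$ with $x=y+o(1)$, and it is good. Every normal coordinate system is of the form $\iota(y)+o(1)$ for a Euclidean motion $\iota$.
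\end{prop}

\begin{proof}
Let $\Gamma$ be the Christoffel symbols in the coordinates $y$. We look for $y=\phi(x)=x+\xi(x)$ such that all curves $s\mapsto\phi(sx)$ are geodesics. This means
\[
(E^2-E)\xi=F,\qquad F=-\Gamma(x+\xi)(x+\xi',x+\xi'),\qquad\xi'=E\xi.
\]
For $\xi,\xi'$ tending to zero, it is equivalent to
\begin{equation}\label{eqn:geo}
\xi(x)=\int_1^\infty\frac{s-1}{s^2}F(sx)\,ds,\qquad\xi'(x)=-\int_1^\infty\frac1{s^2}F(sx)\,ds.
\end{equation}
If $\abs\xi,\abs{\xi'}\leq1$, then $\abs F\leq C\abs x^{1-\mu}$, and the Lipschitz constant of $F$ in $(\xi,\xi')$ is at most $C\abs x^{-\mu}$. Since $\mu\geq2$, \eqref{eqn:geo} is a contraction on the unit ball of bounded holomorphic pairs on $\mathcal U(\eta/2,R')$ when $R'$ is large. The same estimate gives uniqueness along each real ray.

The solution satisfies $\xi=O(\abs x^{1-\mu})$. Hence $\phi$ is a diffeomorphism near infinity, and the coordinates $x$ are good. The speed of the geodesic $r\mapsto\phi(r\theta)$ is constant and tends to $1$. As in the Gauss lemma, $g(\partial_r\phi,\partial_\theta\phi)$ is then independent of $r$. It is $O(r^{1-\mu})$, so it vanishes. Thus $x$ is normal. In any normal coordinates the rays are geodesics, which proves uniqueness.

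Finally, let $x$ be any normal coordinates, with Christoffel symbols $\Gamma'$, and write $y=\phi(x)$. Then $\partial\phi$ is bounded and $\abs{\phi(x)}$ is comparable to $\abs x$. So
\[
\partial_i\partial_j\phi_a=\Gamma'^k_{ij}\partial_k\phi_a-\Gamma^a_{bc}(\phi)\partial_i\phi_b\partial_j\phi_c
\]
is bounded by $C\abs x^{-1-\tau}$ for some $\tau>1$. Integrating twice gives $\partial\phi=A+O(\abs x^{-\tau})$ and $\phi=Ax+c+O(\abs x^{1-\tau})$. The matrix $A$ is orthogonal because $g_{ij}\to\delta_{ij}$ in both systems.
\end{proof}

Applying Proposition \ref{prop:normal} to the good coordinates $\iota(y)$, for all $\iota$, proves Theorem \ref{thm:main1}(I).

In normal coordinates put $h=g-\delta$ and $u(t,\theta)=h(e^t\theta)$, and denote $\partial_t$ by a dot. Since the coordinates are good, Cauchy's estimates give $\abs{\triangle_S^ju}+\abs{\triangle_S^j\dot u}\leq C^{j+1}(2j)!\,e^{-\mu t}$ componentwise. Optimizing in $j$ and using Lemma \ref{lem:level}(b), we find $a\in(0,1]$ such that, for large $t$,
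\begin{equation}\label{eqn:start}
\norm{\Pi_\ell u(t)}+\norm{\Pi_\ell\dot u(t)}\leq Ce^{-2a\ell-\mu t}.
\end{equation}

\section{The Einstein equation in normal coordinates}\label{sec:einstein}

\subsection{The reduced system}

Write $g=dr^2+r^2\gamma$ with $\gamma=g_S+u$. The Riccati, Codazzi and Gauss equations give
\begin{align*}
\cE_1&:=-2r^2\Ric(\partial_r,\partial_r)=\tr_\gamma\ddot\gamma+\tr_\gamma\dot\gamma-\tfrac12\abs{\dot\gamma}_\gamma^2,\\
\cE_2&:=2r\Ric(\partial_r,\cdot)|_{TS}=\dv_\gamma\dot\gamma-d\tr_\gamma\dot\gamma,\\
\cE_3&:=-2\Ric|_{TS}=\ddot\gamma-\dot\gamma\gamma^{-1}\dot\gamma+\mu\dot\gamma+(\tr_\gamma\dot\gamma)(\gamma+\tfrac12\dot\gamma)-2\Ric(\gamma)+2\mu\gamma.
\end{align*}
We separate the linear parts:
\begin{equation}\label{eqn:reduced}
\begin{split}
\cE_1-(\gamma^{ab}-g_S^{ab})(\cE_3)_{ab}&=\partial_t(\partial_t+1)\tr u-N_1(u),\\
\cE_2&=\partial_t(\dv u-d\tr u)-N_2(u),\\
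\pi_\ell\cE_3&=(\partial_t-\ell)(\partial_t+\ell+\mu)\pi_\ell u-\pi_\ell N_3(u).
\end{split}
\end{equation}
For the last line, recall that the linearization of $2\Ric(\gamma)$ at $g_S$ is the Lichnerowicz Laplacian plus a Lie derivative of $g_S$. The former is self-adjoint and equals $\nabla^*\nabla+2n$ on TT tensors. The projection $\pi_\ell$ kills Lie derivatives and multiples of $g_S$. Now apply Lemma \ref{lem:TT}.

The combination in the first line removes $\ddot u$ from $N_1$. So each $N_i(u)$ is a finite sum of contractions of at least two factors taken from
\[
\gamma^{-1}-g_S^{-1},\quad u,\quad\dot u,\quad\nabla u,\quad\nabla\dot u,\quad\nabla^2u.
\]

\subsection{Weighted function spaces}

Fix $a\in(0,1]$; constants may depend on it. We use three weights on $[0,\infty)$:
\[
\sigma_1(t)=a(1-e^{-t/4}),\qquad\sigma_2(t)=t-\sigma_1(t),\qquad\sigma_3(t)=t+\sigma_1(t).
\]
They satisfy $0\leq\sigma_1\leq\sigma_2\leq t\leq\sigma_3\leq t+1$ and $\sigma_3(t)\leq\sigma_2(t+2)$. For one of these weights $\sigma$ and for $d\geq0$, define
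\begin{align*}
\norm f_{\sigma,d}&=\sum_\ell\jl^m\sup_{t\geq0}e^{\ell\sigma(t)+dt}\norm{\Pi_\ell f(t)},\\
[u]_{\sigma,d}&=\sum_\ell\jl^m\sup_{t\geq0}e^{\ell\sigma(t)+dt}\big(\jl^2\norm{\Pi_\ell u(t)}+\jl\norm{\Pi_\ell\dot u(t)}\big).
\end{align*}
These norms define Banach spaces of functions that are continuous, respectively $C^1$, in $t$.

We also need the \emph{periodic} versions of these spaces. There the functions are defined for $\operatorname{Re}t\geq0$, are holomorphic in the interior and are $2\pi i$-periodic. The supremum is taken over the half-plane, with the weights evaluated at $\operatorname{Re}t$.

\begin{lem}\label{lem:product}
For tensors of bounded rank, $\norm{f\otimes f'}_{\sigma,d+d'}\leq C\norm f_{\sigma,d}\norm{f'}_{\sigma,d'}$. If $[u]_{\sigma,\mu}$ and $[v]_{\sigma,\mu}$ are small, then
\[
\norm{N_i(u)-N_i(v)}_{\sigma,2\mu}\leq C\big([u]_{\sigma,\mu}+[v]_{\sigma,\mu}\big)[u-v]_{\sigma,\mu}.
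\]
The same holds in the periodic spaces.
\end{lem}

\begin{proof}
Let $\ell\leq\ell'$. By Lemma \ref{lem:level}, $\Pi_\ell f\otimes\Pi_{\ell'}f'$ has at most $2\ell+1$ nonzero levels $j$. Each of them has norm at most $C\jl^{\mu/2}\norm{\Pi_\ell f}\norm{\Pi_{\ell'}f'}$. Also $e^{j\sigma}\leq e^{\ell\sigma}e^{\ell'\sigma}$ and $\langle j\rangle\leq2\langle\ell'\rangle$. Since $1+\mu/2\leq m$, summation gives the first claim. The second follows from the form of $N_i$ and the Neumann series for $\gamma^{-1}$.
\end{proof}

We use two right inverses of $\partial_t+b$:
\[
I_bf(t)=-\int_0^\infty e^{bs}f(t+s)\,ds,\qquad J_bf(t)=\int_0^te^{-b(t-s)}f(s)\,ds.
\]

\begin{lem}\label{lem:ode}
Suppose that $\norm{f(t)}\leq e^{-\ell\sigma(t)-dt}$.
\begin{enumerate}[(a)]
\item If $b\leq d-\frac14$, or if $\sigma=\sigma_3$ and $b\leq\ell+d-\frac14$, then
\[
\norm{I_bf(t)}\leq C\jl^{-1}e^{-\ell\sigma(t)-(d-1/4)t}.
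\]
This also holds for periodic functions, and $I_b$ preserves that class.
\item If $\sigma\in\{\sigma_1,\sigma_2\}$ and $d\geq\mu+\frac14$, then $\norm{J_{\ell+\mu}f(t)}\leq C\jl^{-1}e^{-\ell\sigma(t)-\mu t}$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (a) we have $\ell\sigma'+d-b\geq\ell\sigma_1'+\frac14$, so
\[
e^{\ell\sigma(t)+dt}\norm{I_bf(t)}\leq e^{t/4}\int_t^\infty e^{-s/4}e^{-\ell(\sigma_1(s)-\sigma_1(t))}\,ds.
\]
In case (b) we have $1-\sigma'\geq\sigma_1'$, so
\[
e^{\ell\sigma(t)+\mu t}\norm{J_{\ell+\mu}f(t)}\leq\int_0^te^{-s/4}e^{-\ell(\sigma_1(t)-\sigma_1(s))}\,ds.
\]
Since $e^{-s/4}=4\sigma_1'(s)/a$, both integrals are at most $\min\{4,4/(a\ell)\}$.
\end{proof}

\subsection{Integral equations}

Put $p(u)=I_0I_1N_1(u)$ and
\begin{equation}\label{eqn:T}
Tu=\tfrac1np(u)g_S+K\Big(I_0N_2(u)+\tfrac{n-1}n\,dp(u)\Big)+\sum_{\ell\geq2}L_\ell I_{-\ell}\pi_\ell N_3(u).
\end{equation}
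We write $T^0$ for the choice $L_\ell=J_{\ell+\mu}$, and $T^\infty$ for the choice $L_\ell=I_{\ell+\mu}$.

\begin{prop}\label{prop:T}
Let $(T,\sigma)$ be $(T^0,\sigma_1)$, $(T^0,\sigma_2)$ or $(T^\infty,\sigma_3)$. There is $\varepsilon_0>0$ with the following properties.
\begin{enumerate}[(a)]
\item If $[H]_{\sigma,\mu}\leq\varepsilon_0$, then $u=H+Tu$ has a unique solution with $[u]_{\sigma,\mu}\leq2\varepsilon_0$, and $[u]_{\sigma,\mu}\leq2[H]_{\sigma,\mu}$. For $T^\infty$ this also holds in the periodic space, and
\[
[u-H]_{\sigma_3,2\mu-1/2}\leq C[H]^2_{\sigma_3,\mu}.
\]
\item If $dr^2+r^2(g_S+u)$ is Ricci-flat and $[u]_{\sigma,\mu}\leq\varepsilon_0$, then
\[
u=\sum_\ell e^{-(\ell+\mu)t}V_\ell+Tu
\]
for some $V_\ell\in\cW_\ell$. For $T^0$ we have $V_\ell=\pi_\ell u(0)$.
\end{enumerate}
\end{prop}

\begin{proof}
Each term of \eqref{eqn:T} gains a factor $\jl^{-2}$ over the $N_i$, by Lemma \ref{lem:ode} and \eqref{eqn:K}. For the last term we use $\pi_\ell=\pi_\ell\Pi_\ell$. The $t$-derivative of each term gains $\jl^{-1}$, because $\partial_tI_bf=f-bI_bf$, and similarly for $J_b$. With Lemma \ref{lem:product} this gives
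\[
[Tu-Tv]_{\sigma,d}\leq C\big([u]_{\sigma,\mu}+[v]_{\sigma,\mu}\big)[u-v]_{\sigma,\mu},
\]
where $d=\mu$ for $T^0$ and $d=2\mu-\frac12$ for $T^\infty$. Since $T0=0$, part (a) follows from the contraction principle.

In (b), the left-hand sides of \eqref{eqn:reduced} vanish. Note that
\[
\dv u-d\tr u=\dv u^\perp-\tfrac{n-1}n\,d\tr u.
\]
The difference $w=u-Tu$ is bounded by $Ce^{-\mu t}$ with $\mu\geq2$, so it contains none of the homogeneous solutions $1$, $e^{-t}$, $e^{\ell t}$. The first equation gives $\tr w=0$, the second gives $w^\perp=0$, and the third gives $\pi_\ell w=e^{-(\ell+\mu)t}V_\ell$. Finally, $\pi_\ell T^0u$ vanishes at $t=0$.
\end{proof}

\section{The expansion at infinity}\label{sec:infinity}

\subsection{Proof of Theorem \ref{thm:main1}}

It remains to prove (II) and (III). Rescaling $g$ to $\lambda^{-2}g$ and $x$ to $x/\lambda$ replaces $u(t)$ by $u(t+\log\lambda)$ and $W_\ell$ by $\lambda^{-\ell-\mu}W_\ell$. We use this freely.

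{\bf Step 1. The series.} Let $(W_\ell)$ satisfy \eqref{eqn:growth}, and put
\[
H=\sum_\ell\widehat W_\ell=\sum_\ell e^{-(\ell+\mu)t}W_\ell(\theta).
\]
After rescaling, $[H]_{\sigma_3,\mu}\leq C\sum\jl^{m+2}e^\ell\norm{W_\ell}$ is small. Let $u$ be the periodic solution of $u=H+T^\infty u$. By uniqueness it is real for real $t$.

Each $\Pi_\ell u$ is a holomorphic function of $e^{-t}$ on the unit disc, and it vanishes there at the origin to order at least $\ell+\mu$. Similarly $\Pi_\ell(u-H)$ vanishes to order at least $\ell+2\mu-\frac12$, hence to order at least $\ell+2\mu$. Thus $u=\sum_ke^{-kt}h_k(\theta)$, where
\begin{equation}\label{eqn:levels}
h_k\ \text{has levels}\leq k-\mu,\qquad q_k:=h_k-W_{k-\mu}\ \text{has levels}\leq k-2\mu.
\end{equation}
Here $W_\ell=0$ for $\ell<2$. In particular $q_k\perp\cW_{k-\mu}$. We extend $h_k$ and $q_k$ homogeneously of degree $-k$.

By Cauchy's estimates and Lemma \ref{lem:level}, the $h_k|_S$ are uniformly bounded polynomials of degree at most $k-\mu+2\leq k$. They are therefore bounded by $C^k$ on a fixed complex neighborhood of $S$. So $u$ is analytic at infinity.

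The operator $I_b$ multiplies $e^{-kt}$ by $1/(b-k)$. Hence $q_k$ is a universal polynomial in the $h_j$ with $j<k$, with no constant or linear term. By induction, $h_k=0$ for $k<m$. It follows that $q_k=0$ for $k<2m$, and that $q_k$ involves only the $h_j$ with $j\leq k-m$. So $q_k$ is a universal polynomial in $W_2,\dots,W_{k-2m+2}$.

{\bf Step 2. The series is Ricci-flat.} By \eqref{eqn:reduced} and \eqref{eqn:T}, the metric of Step 1 satisfies
\[
\cE_1=(\gamma^{ab}-g_S^{ab})(\cE_3)_{ab},\qquad K\cE_2=0,\qquad\pi_\ell\cE_3=0\quad\text{for all }\ell.
\]
Its Ricci tensor is a convergent sum of homogeneous terms. Suppose that it is not zero, and let $U$ be the leading term. It has degree $-k-2$ with $k\geq m$. The three equations say that $U$ has the form considered in Lemma \ref{lem:bianchi}. The leading term of the contracted Bianchi identity is $B(U)=0$. So $U=0$, a contradiction. This proves (III).

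{\bf Step 3. Every end arises in this way.} Let $u$ describe a Ricci-flat ALE end in normal coordinates, and take $a$ from \eqref{eqn:start}. Since $\sigma_1\leq a$, we may rescale so that $[u]_{\sigma_1,\mu}\leq\varepsilon$, with $\varepsilon$ as small as we like. By Proposition \ref{prop:T}(b),
\[
u=H^0+T^0u,\qquad H^0=\sum_\ell e^{-(\ell+\mu)t}\pi_\ell u(0).
\]
Because $\sigma_2\leq t$, we have $[H^0]_{\sigma_2,\mu}\leq C\varepsilon$. So the same equation has a solution $v$ with $[v]_{\sigma_2,\mu}\leq C\varepsilon$. Since $\sigma_1\leq\sigma_2$, uniqueness for the weight $\sigma_1$ gives $v=u$.

Now replace $u(t)$ by $u(t+2)$. Then $[u]_{\sigma_3,\mu}\leq C\varepsilon$. By Proposition \ref{prop:T}(b), $u=H+T^\infty u$ with $H=\sum e^{-(\ell+\mu)t}W_\ell$ and $W_\ell\in\cW_\ell$. We have $[H]_{\sigma_3,\mu}=[u-T^\infty u]_{\sigma_3,\mu}\leq C\varepsilon$, so \eqref{eqn:growth} holds. By uniqueness, $u$ is the restriction to real $t$ of the periodic solution of Step 1. This proves (II).\qed

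\subsection{Proof of Theorem \ref{thm:main2}}

Part (a) follows from Theorem \ref{thm:main1} and Lemma \ref{lem:weyl}.

For (b), we introduce a filtration. Let $\cF^d$ be the class of tensor fields near infinity that have an asymptotic expansion $\sum_kf_k$, where $f_k$ is homogeneous of degree $-k$ and $f_k|_S$ has levels at most $k-d$. By Lemma \ref{lem:level},
\[
\cF^d\otimes\cF^{d'}\subset\cF^{d+d'},\qquad\partial\cF^d\subset\cF^{d+1},
\]
and contractions preserve $\cF^d$. The field $x$, constant vectors and constant $2$-forms lie in $\cF^{-1}$. So by Taylor's formula, if $f\in\cF^d$, $c\in\Real^m$ and $\xi\in\cF^{\mu-1}$, then
\begin{equation}\label{eqn:taylor}
f(x+c)\in\cF^d,\qquad f(x+\xi)-f(x)\in\cF^{d+\mu}.
\end{equation}
By \eqref{eqn:levels}, $h\in\cF^\mu$ and $h-H\in\cF^{2\mu}$. Therefore
\begin{equation}\label{eqn:RW}
\bR(h)-\bW\in\cF^{2\mu+2}.
\end{equation}

For orthogonal $\iota$ we have $x'=\iota(x)$ exactly, and (b) is clear. So assume that $x'=x-c+o(1)$. In the good coordinates $y=x-c$ the metric is $\delta+\tilde h$, with $\tilde h=h(\cdot+c)\in\cF^\mu$. Its Christoffel symbols lie in $\cF^{\mu+1}$. We have $y=x'+\xi(x')$, where $\xi$ solves \eqref{eqn:geo}.

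The integrals in \eqref{eqn:geo} multiply each homogeneous term by a constant. So by \eqref{eqn:taylor}, all Picard iterates starting from zero lie in $\cF^{\mu-1}$. Each iteration improves the error by a factor $\abs x^{-\mu}$, hence $\xi\in\cF^{\mu-1}$. The metric $\delta+h'$ in the coordinates $x'$ therefore satisfies
\[
h'_{ij}-\tilde h_{ij}-\partial_i\xi_j-\partial_j\xi_i\in\cF^{2\mu}.
\]
Apply $\bR$, which kills $\partial_i\xi_j+\partial_j\xi_i$, and use \eqref{eqn:RW}. We obtain
\[
\bW'-\bW(\cdot+c)\in\cF^{2\mu+2}.
\]
This difference is a Weyl field. By Lemma \ref{lem:weyl}, its term of degree $-\ell-m$ has level $\ell$. Membership in $\cF^{2\mu+2}$ allows only levels up to $\ell-\mu$ in this degree. So the difference is zero, which proves (b).

For (c), let $\psi$ be a deck transformation. Then $x\circ\psi$ is normal, so it equals $\iota_\psi(x)+o(1)$ for a motion $\iota_\psi$. By Theorem \ref{thm:main1}(I), $\iota_\psi$ determines $\psi$, and by (b) it preserves $\bW$. This realizes $G$ as a finite group of motions. Take one of its fixed points as the origin. Then $x\circ\psi=\iota_\psi(x)$ exactly, so this group acts freely near infinity.

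Conversely, given $(G,\bW)$, take a fixed point of $G$ as the origin. The metric given by (a) is $G$-invariant, so it descends to an end. Finally, an isometry of ends lifts to the covers and maps normal coordinates to normal coordinates, so it relates the two pairs by a motion. If two pairs are related by a motion, then (b) lets us choose normal coordinates in which they are equal. By (a), the ends are then isometric.\qed

\begin{proof}[Proof of Corollary \ref{cor:center}]
We have $\bW\neq0$, since otherwise $h=0$. By Theorem \ref{thm:main2}(b), moving the origin by $c$ keeps $\bW^{(0)}$ and replaces $\bW^{(1)}$ by $\bW^{(1)}+c_i\partial_i\bW^{(0)}$. The map $c\mapsto c_i\partial_i\bW^{(0)}$ is injective, because a nonzero decaying field cannot be constant along all lines in one direction. So exactly one $c$ makes the new $\bW^{(1)}$ orthogonal to the image of this map. The condition is invariant under $O(m)$, and Theorem \ref{thm:main1}(I) completes the proof.
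\end{proof}

\section{Bianchi and harmonic coordinates}\label{sec:gauge}

\subsection{Proof of Theorem \ref{thm:gauge}(a)}

We start from normal coordinates and look for $y=x+\xi$ with
\begin{equation}\label{eqn:gaugeeq}
A^{ij}(\partial_i\partial_jy_l-\Gamma_{ij}^k\partial_ky_l)=0.
\end{equation}
For $A^{ij}=g^{ij}$, this says that $y$ is harmonic. If $A^{ij}$ is the inverse of the matrix $\partial_iy\cdot\partial_jy$, it says that the Christoffel symbols in the coordinates $y$ satisfy $\delta^{ij}\Gamma^k_{ij}=0$, which is the Bianchi condition. Since $B(H)=0$, in both cases \eqref{eqn:gaugeeq} takes the form
\begin{equation}\label{eqn:xi}
r\triangle\xi=rB(h-H)+Q.
\end{equation}
Here $Q$ is analytic in $h$, $r\partial h$, $\partial\xi$ and $r\partial^2\xi$, equivariant, and at least quadratic. At $\xi=0$ the right-hand side is $O(r^{-2m})$.

For nonintegral $\beta>0$, the Laplacian on $\{r>R\}$ has a right inverse from the H\"older space $C^{\alpha}$ with decay $r^{-\beta-2}$ to $C^{2,\alpha}$ with decay $r^{-\beta}$. Its norm is independent of $R$; see \cite{Mey} and \cite[\S3.2]{WY}. We may assume $\varepsilon<1$. For large $R$, the contraction principle and interior estimates give a solution $\xi=O(r^{1-2m+\varepsilon})$. Since $h=H+O(r^{-2m})$, this proves the first claim.

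Now let $m\geq5$, so that $\mu\geq3$. Write $\xi=e^t\zeta$. On spherical harmonics of degree $j$,
\[
r\triangle\xi=(\partial_t+1-j)(\partial_t+1+j+\mu)\zeta,
\]
and we invert this operator by $I_{1+j+\mu}I_{1-j}$. We work in the periodic space with norm $[\zeta]_{\sigma_3,\mu}+\Vert\ddot\zeta\Vert_{\sigma_3,\mu}$.

After rescaling, Proposition \ref{prop:T}(a) and Lemma \ref{lem:product} show that the right-hand side of \eqref{eqn:xi} is small in $\norm\cdot_{\sigma_3,2\mu-1/2}$, with a small Lipschitz constant in $\zeta$. On level $\ell$ we have $\abs{j-\ell}\leq1$. Lemma \ref{lem:ode}(a) applies to $I_{1-j}$. It then applies to $I_{1+j+\mu}$ with $d=2\mu-\frac34$, because
\[
1+j+\mu\leq\ell+\mu+2\leq\ell+2\mu-1.
\]
The equation itself controls $\ddot\zeta$. So the contraction principle gives a periodic solution.

As in Step 1 above, $\zeta$ is analytic at infinity. Comparing the lowest order terms gives $\zeta=O(r^{-2m})$. Hence $(1/r,\theta)\mapsto(1/\abs y,y/\abs y)$ is an analytic diffeomorphism near $\{0\}\times S$. In the coordinates $y$ the metric is therefore analytic at infinity and equal to $\delta+H+O(\abs y^{-2m})$.\qed

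\subsection{Proof of Theorem \ref{thm:gauge}(b)}

Let $P_{ij}=W_{iabj}x_ax_b$, so that $h=P/\abs x^6+O(\abs x^{-5})$. The standard second order expansion of the Ricci tensor is
\[
2\Ric_{ij}=-\triangle h_{ij}+\partial_iB(h)_j+\partial_jB(h)_i+h_{ab}\partial_i\partial_jh_{ab}+\tfrac12\partial_ih_{ab}\partial_jh_{ab}+\cdots.
\]
The omitted terms are of higher order, or are quadratic terms in which a derivative index is contracted or the trace of $h$ occurs. In Bianchi coordinates $B(h)=0$. In harmonic coordinates
\[
B(h)_j=h_{ab}\partial_ah_{bj}-\tfrac14\partial_j(h_{ab}h_{ab})+\text{cubic terms}.
\]
In both cases
\[
\triangle h_{ij}=\frac{Z_{ij}(x)}{\abs x^{16}}+O(\abs x^{-11})
\]
for a matrix $Z$ of homogeneous polynomials of degree six.

We compute $Z$ modulo $\abs x^2$. Only the terms in which both derivatives fall on a power of $\abs x$ contribute, and each derivative then produces a factor $x$. The omitted quadratic terms and the term $h_{ab}\partial_ah_{bj}$ drop out, because $P_{ij}x_j=0$ and $P_{ii}=0$. Thus
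\[
Z_{ij}\equiv\lambda\,x_ix_jP_{ab}P_{ab}\pmod{\abs x^2}.
\]
Here $\lambda=48+18=66$ in Bianchi coordinates, and $\lambda=66-84=-18$ in harmonic coordinates.

Let $f(t)$ and $Z^{(6)}$ be the components of degree six of $h(e^t\theta)$ and $Z|_S$. Then
\[
(\partial_t-6)(\partial_t+8)f=e^{-8t}Z^{(6)}+O(e^{-9t}).
\]
Since $f$ is bounded, $f=-\frac1{14}te^{-8t}Z^{(6)}+O(e^{-8t})$. So $Y=-Z^{(6)}/14$. It vanishes exactly when $\abs x^2$ divides $Z$, that is, when $P_{ab}P_{ab}$ vanishes on the complex null cone.

Let $x\in\mathbb C^4$ be a nonzero null vector. Choose null vectors $e_\pm\perp x$ with $\langle e_+,e_-\rangle=1$ and $x\wedge e_\pm\in\Lambda^\pm$. Since $P$ is trace-free and annihilates $x$,
\[
P_{ab}P_{ab}=2P(e_+,e_+)P(e_-,e_-)=2W^+(x\wedge e_+,x\wedge e_+)\,W^-(x\wedge e_-,x\wedge e_-).
\]
As $x$ varies, the lines spanned by $x\wedge e_+$ and $x\wedge e_-$ run through all pairs of null lines in $\Lambda^+$ and $\Lambda^-$. A nonzero trace-free quadratic form does not vanish on all null vectors. So $Y=0$ if and only if $W^+=0$ or $W^-=0$.\qed

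\section{Holonomy and conformal compactification}\label{sec:app}

\subsection{Proof of Theorem \ref{thm:app}(a)}

Let $e$ be the orthonormal frame that is parallel along rays and tends to the coordinate frame. It solves $Ee=-\Gamma(x,e)$. Hence it is analytic at infinity, and it differs from the coordinate frame by an element of $\cF^\mu$. Let $\mathsf A$ and $\mathsf F$ be the connection and curvature forms in this frame. Then $\mathsf A=O(r^{-m-1})$ and $E\lrcorner\,\mathsf A=0$, so $\mathcal L_E\mathsf A=E\lrcorner\,\mathsf F$. Also $\mathsf F-\bW\in\cF^{2\mu+2}$ by \eqref{eqn:RW}.

In this frame the holonomy algebra is constant along rays. It is the same on all rays, since parallel transport along arcs of large great circles tends to the identity. It contains the values of $\mathsf F$. If $\mathsf F$ takes values in a subalgebra $\mathfrak h$, then so does $\mathsf A$, and the holonomy algebra lies in $\mathfrak h$. So it suffices to show that $\mathsf F$ takes values in $\mathfrak h$ if and only if $\bW$ does.

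Denote by $\perp$ the component in $\mathfrak h^\perp$. Pairing with constant $2$-forms shows that each component of $\mathsf F^\perp-\bW^\perp$ is a $2$-form in $\cF^{2\mu+1}$. On the other hand, by Lemma \ref{lem:level}(b), a harmonic $2$-form that is homogeneous of degree $-k<0$ has only levels $\geq k-\mu-1$. So it lies in $\cF^{2\mu+1}$ only if it is zero. Since $\bW$ is harmonic, $\mathsf F^\perp=0$ implies $\bW^\perp=0$.

Conversely, let $\bW^\perp=0$, and suppose that $\mathsf F^\perp$ has a nonzero leading term of degree $-k$. Then $\mathsf A^\perp=O(r^{1-k})$. Since $g$ is Ricci-flat, $d_{\mathsf A}\mathsf F=0$ and $d_{\mathsf A}^*\mathsf F=0$. In the $\mathfrak h^\perp$ components of these equations, each bracket contains a factor $\mathsf A^\perp$ or $\mathsf F^\perp$, and so is $O(r^{-k-m-1})$. Hence the leading term of $\mathsf F^\perp$ is closed and coclosed for the flat metric. Its components are harmonic and lie in $\cF^{2\mu+1}$, a contradiction.\qed

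\subsection{Proof of Theorem \ref{thm:app}(b)}

With $\rho=\abs z=1/r$ we have $r^{-4}g=d\rho^2+\rho^2\gamma$. Its components in the coordinates $z$ are
\[
\delta+\sum_k\abs z^kh_k(z/\abs z).
\]
Let $m$ be even. The substitution $(t,\theta)\mapsto(t+i\pi,-\theta)$ commutes with $T^\infty$ and fixes $H$. By uniqueness it fixes $u$, so $h_k(-\theta)=(-1)^kh_k(\theta)$. Since $h_k|_S$ is a polynomial of degree at most $k$, the term $\abs z^kh_k(z/\abs z)$ is a homogeneous polynomial. These polynomials are bounded by $C^k$ on $S$, so their sum is real analytic near $0$.

If $m$ is odd and $W_\ell$ is the first nonzero moment, then the leading term of the sum is $\abs z^{m-2}W_\ell(z)$. This is not a polynomial, so the sum is not smooth at $0$.\qed

\end{document}
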